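# The Lipschitz Continuity of the Integrated Density of States for Schrödinger Operators with Random Magnetic Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle in dimension $d\ge2$ whose only source of disorder is a random magnetic field. On the lattice we prove that the density of states exists and is bounded by $C/|E|$ at almost every energy $E$. This holds for the random flux model with any bounded flux density, the uniform one included, and for $\mathrm U(n)$ and $\mathrm{SU}(n)$ gauge fields at every coupling. In the continuum we prove local boundedness of the density of states for a class of bounded fields which fluctuate on all small scales. Both results come from Wegner estimates that are linear in the volume and in the length of the energy interval. As a consequence, the uniform random flux model shows Anderson localization at its band edges.

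**Contents.** 1 Introduction. 2 Schrödinger Operators with Random Magnetic Fields. 3 Existence of the Density of States. 4 Examples Illustrating the Results of Section 3. A On the Currents of Eigenfunctions.

## 1 Introduction

A magnetic field that varies randomly in space scatters a quantum particle even when there is no scalar potential. Such fields occur in the theory of the half-filled Landau level [13] and, as link variables, in lattice gauge theory. The standard example is the random flux model on $\mathbb Z^2$ [1]. Its density of states has been studied extensively in physics. To our knowledge it has not been shown to exist: at general energies, the integrated density of states was only known to be log-Hölder continuous [5].

The aim of this paper is to prove that the integrated density of states of such models is locally Lipschitz continuous. On the lattice the band centre $E=0$ has to be excepted, and there our bound grows like $1/|E|$. Up to subpolynomial factors, this is the singularity predicted in two dimensions [9, 18].

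We start from the strategy by which Hupfer, Leschke, Müller and Warzel [16] obtain a Wegner estimate [22] for a non-random magnetic field and a random scalar potential. One splits off a single scalar random variable with a local effect, averages over it uniformly in the remaining disorder, and sums over the volume. In [16] this variable multiplies a non-negative function, so that the spectral averaging of [4] applies. A magnetic perturbation has no sign. The derivative of an eigenvalue is now a current, and we average its absolute value by counting level crossings. It then remains to show that an eigenfunction carries a current wherever it has its mass.

The use of currents for this problem is due to Erdős and Hasler [7, 8]. Their Wegner estimates contain a higher power of the volume and therefore give no regularity of the integrated density of states. On the lattice they are also confined to the outer part of the band and to fluxes away from $0$ and $\pi$. Our lattice result has none of these restrictions. The lower bounds on currents which make this possible are deterministic and are proved in Appendix A.

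## 2 Schrödinger Operators with Random Magnetic Fields

### 2.1 Basic notation

Throughout, $d\ge2$. We write $x\sim y$ for neighbours in $\mathbb Z^d$ and put $Q_r:=\{x\in\mathbb Z^d:|x|_\infty\le r\}$. A *box* is a product of $d$ intervals of integers. It carries either the free or the periodic boundary condition, and in the second case it is regarded as a torus. The symbol $|\cdot|$ also denotes cardinality or Lebesgue measure. The positive constants $C,c$ may change from line to line. They never depend on the volume or on the realization of the field.

The *gauge group* $G$ is $\mathrm U(n)$, $n\ge1$, or $\mathrm{SU}(n)$, $n\ge2$, with normalized Haar measure $dU$. Ordinary magnetic fields correspond to $G=\mathrm U(1)$. We identify $\mathbb C^n$ with $\mathbb R^q$, $q:=2n$, and set
$$|u\wedge v|:=\big(|u|^2|v|^2-(\operatorname{Re}\langle u,v\rangle)^2\big)^{1/2}.$$
This vanishes exactly when $u$ and $v$ lie on a common real line through the origin.

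Fix a finite set $\mathcal T$ of matrices with eigenvalues in $\{0,\pm i\}$ which spans the Lie algebra of $G$. The group acts transitively on the unit sphere. Hence the vectors $Tv$, $T\in\mathcal T$, span the real orthogonal complement of any $v\ne0$, and compactness of the sphere gives
$$|u\wedge v|\le C\sum_{T\in\mathcal T}|\operatorname{Re}\langle u,Tv\rangle|.\tag{2.1}$$

### 2.2 Basic assumptions

A *random gauge field* on a box $\Lambda$ is a family of $G$-valued random links $U_{xy}=U_{yx}^{-1}$, one for each edge. We require one property, with a constant $K$.

**(H)** For every set $\mathcal E$ of edges there is a probability measure $\mathbb P_{\mathcal E}$ for the links outside $\mathcal E$ such that, for all measurable $f\ge0$,
$$\mathbb E f\le K^{|\mathcal E|}\int\mathbb P_{\mathcal E}(dU_{\mathcal E^c})\int dU_{\mathcal E}\,f(U).$$

In the continuum we consider a locally Lipschitz random vector potential $A$ on $\mathbb R^d$ with field $B=dA$, and a fixed scalar potential with $|V|\le K$. We require three properties.

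**(B)** The field $B$ is bounded by $K$ and has Lipschitz constant at most $K$. Every closed ball of radius $K$ contains a point where $|B|\ge1/K$.

**(R)** There are $a_1,a_2,\ldots\in C^1_c(\mathbb R^d;\mathbb R^d)$ whose translates $a_{i,y}:=a_i(\cdot-y)$, $y\in\mathbb Z^d$, have the following property. A continuous vector field on an open set $O$ vanishes if it is orthogonal to all $a_{i,y}$ supported in $O$.

**(D)** For each $i$ there is a constant $K_i$, and for each $y$ a random vector potential $A'$, such that for all measurable gauge-invariant $f\ge0$,
$$\mathbb E f(A)\le K_i\,\mathbb E\int_{-K_i}^{K_i}f(A'+\lambda a_{i,y})\,d\lambda .$$

**Remark 2.1.** Properties (H) and (D) take the place of the one-parameter decomposition in [16]. Neither requires independence, stationarity or smooth densities.

### 2.3 Definition of the operators

On the lattice we fix arbitrary signs $s_{xy}=s_{yx}\in\{\pm1\}$ and put $W_{xy}:=s_{xy}U_{xy}$. Except in Subsection 4.2, the reader may take all signs equal to one. On $\ell^2(\Lambda;\mathbb C^n)$ define
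$$(H_\Lambda\psi)(x):=\sum_{y\in\Lambda,\ y\sim x}W_{xy}\psi(y).$$
Its spectrum lies in $[-2d,2d]$. The *current* of $\psi$ through the edge $e=(x,y)$ is
$$J_e(\psi):=|\psi(x)\wedge W_{xy}\psi(y)|.$$
Let $\partial_{e,T}H_\Lambda$ be the derivative at $t=0$ when $U_{xy}$ is replaced by $e^{tT}U_{xy}$. Its expectation in $\psi$ is $2\operatorname{Re}\langle\psi(x),TW_{xy}\psi(y)\rangle$. By (2.1),
$$J_e(\psi)\le C\sum_{T\in\mathcal T}|\langle\psi,\partial_{e,T}H_\Lambda\,\psi\rangle|.\tag{2.2}$$

In the continuum, $\Lambda$ is an open cube with edges parallel to the axes. We put $\Pi:=-i\nabla-A$ and $H_\Lambda(A):=\Pi^2+V$ with the Dirichlet boundary condition. The current of $\psi$, tested against a vector field $a$, is
$$j_\psi(a):=\operatorname{Re}\langle a\psi,\Pi\psi\rangle .$$

Functions are extended by zero outside $\Lambda$. For $x\in\mathbb Z^d$, let $\|\psi\|_x$ be $|\psi(x)|$ on the lattice and the $L^2$-norm of $\psi$ on $x+[0,1)^d$ in the continuum. We call $x$ *dominant* for $\psi\neq0$ if
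$$\|\psi\|_y\le2^{|y-x|_1}\|\psi\|_x\quad\text{for all }y.$$

### 2.4 The integrated density of states

For a Borel set $I\subset\mathbb R$, let $\nu_\Lambda(I)$ be the number of eigenvalues of $H_\Lambda$ in $I$, counted with multiplicity. A *density-of-states measure* $\nu$ is any vague limit of $\mathbb E\nu_\Lambda/|\Lambda|$ as all sides of $\Lambda$ tend to infinity, with the constants of Subsection 2.2 held fixed. Its distribution function is the *integrated density of states*.

For a stationary field on $\mathbb Z^d$ with all signs equal to one, comparison of moments shows that the limit exists. It is the averaged trace, at one site, of the spectral measure of the infinite-volume operator.

## 3 Existence of the Density of States

### 3.1 A Wegner estimate on the lattice

**Theorem 3.1.** *There are constants $L_0=L_0(d,G)$ and $C=C(d,G,K)$ with the following property. Let $\Lambda$ be a box with all sides at least $L_0$, with either boundary condition, and let the gauge field have property* (H). *Then*
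$$\mathbb E\int_I|E|\,\nu_\Lambda(dE)\le C\,|\Lambda|\,|I|\tag{3.1}$$
*for every Borel set $I\subset\mathbb R$.*

**Remark 3.2.** (i) The weight $|E|$ cannot be dropped in finite volume. A free box with an odd number of sites has the eigenvalue $0$ for every field.

(ii) The statement is false for $d=1$ and the free boundary condition, because the field can then be removed by a gauge transformation.

*Proof of Theorem 3.1.* By Proposition A.2, almost surely every normalized eigenfunction $\psi$ with eigenvalue $E$ satisfies
$$|E|\le C\sum_e w_eJ_e(\psi).\tag{3.2}$$
The weight $w_e\ge0$ depends only on links within a fixed distance of $e$. It does not depend on $U_e$, and its Haar integral is at most $C$.

Let $\pi_E$ be the eigenprojection for $E$ and put
$$\Phi_{e,T}:=\sum_{E\in I}\|\pi_E(\partial_{e,T}H_\Lambda)\pi_E\|_1,$$
where $\|\cdot\|_1$ is the trace norm. Sum (3.2) over an orthonormal basis of eigenfunctions with eigenvalues in $I$ and use (2.2). This gives
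$$\int_I|E|\,\nu_\Lambda(dE)\le C\sum_{e,T}w_e\Phi_{e,T}.$$

Haar measure is invariant under $U_e\mapsto e^{tT}U_e$, so we may insert an average over $t\in[0,2\pi)$. Only $2n$ rows of $H_\Lambda$ depend on $t$. Lemma 3.3 below therefore yields
$$\int dU_e\,\Phi_{e,T}\le\frac{4n}{2\pi}|I|,$$
whatever the other links are.

Now apply (H), with $\mathcal E$ consisting of $e$ and the edges on which $w_e$ depends. Integrating over $U_e$ first gives $\mathbb E[w_e\Phi_{e,T}]\le C|I|$. There are at most $d|\Lambda|$ edges, and (3.1) follows. ∎

The following lemma is our substitute for spectral averaging.

**Lemma 3.3.** *Let $H(t)$ be a Hermitian matrix whose entries are trigonometric polynomials of degree at most one, and suppose that at most $r$ rows depend on $t$. Then*
$$\int_0^{2\pi}\sum_{E\in I}\|\pi_E(t)H'(t)\pi_E(t)\|_1\,dt\le2r|I| .$$

*Proof.* Choose real-analytic eigenvalue branches $E_j(t)$ [17, Ch. II]. The eigenvalues of $\pi_EH'\pi_E$ on the range of $\pi_E$ are the slopes of the branches through $(t,E)$. By a change of variables, the integral therefore equals
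$$\sum_j\int_0^{2\pi}1_I(E_j(t))\,|E_j'(t)|\,dt=\int_I\#\{(j,t):E_j(t)=E\}\,dE .$$
The function $\det(H(t)-E)=\prod_j(E_j(t)-E)$ is a trigonometric polynomial in $t$ of degree at most $r$. Unless $E$ is an eigenvalue of $H(0)$, it is not identically zero. It then has at most $2r$ zeros in $[0,2\pi)$, counted with multiplicity. ∎

### 3.2 A Wegner estimate in the continuum

**Theorem 3.4.** *Let $A$ have the properties* (B), (R) *and* (D). *For every $E_0\in\mathbb R$ there are $L_0$ and $C$ such that*
$$\mathbb E\nu_\Lambda(I)\le C\,|\Lambda|\,|I|$$
*for all cubes with side at least $L_0$ and all Borel sets $I\subset(-\infty,E_0]$.*

*Proof.* Take $m$ and $c_0$ from Proposition A.5 and put $L_0:=m$. Consider pairs $(x,a)$, where $x\in\mathbb Z^d$ and $a=a_{i,y}$ with $i\le m$ and $|y-x|_\infty\le m$.

Call a normalized eigenfunction $\psi$ of $H_\Lambda(A)$ *active* for $(x,a)$ if $A$ obeys (B), its eigenvalue is at most $E_0$, the site $x$ is dominant for $\psi$, and
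$$|j_\psi(a)|\ge c_0\|\psi\|_x^2 .$$
Let $\Phi_{x,a}(A)$ be the supremum of $\sum_\psi|j_\psi(a)|$ over all orthonormal families of active eigenfunctions with eigenvalues in $I$. This function is gauge invariant. As a supremum over a Borel family it is universally measurable, which suffices for (D).

By Lemma A.1 and Proposition A.5, each normalized eigenfunction with eigenvalue in $I$ satisfies
$$1\le C\sum_{(x,a):\ \psi\text{ active}}|j_\psi(a)| .$$
Summation over an eigenbasis gives $\nu_\Lambda(I)\le C\sum_{x,a}\Phi_{x,a}(A)$. At most $C|\Lambda|$ pairs contribute. By (D) and Lemma 3.5 below, each term has expectation at most $C|I|$. ∎

The perturbation now has infinite rank. We can nevertheless count those crossings which belong to active eigenfunctions.

**Lemma 3.5.** *For every vector potential $A'$ and every pair $(x,a)$ as above,*
$$\int_{-K_i}^{K_i}\Phi_{x,a}(A'+\lambda a)\,d\lambda\le C|I| .$$

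*Proof.* Put $\Pi_\lambda:=-i\nabla-A'-\lambda a$. The operators $H_\Lambda(A'+\lambda a)$ form an analytic family with compact resolvents, so their eigenvalues lie on countably many real-analytic branches [17, Ch. VII]. We discard the countably many $\lambda$ at which two different branches meet.

For eigenfunctions $\psi$ at $\lambda$ and $\psi'$ at $\lambda'$, define
$$b(\psi',\psi):=\langle a\psi',\Pi_\lambda\psi\rangle+\langle\Pi_{\lambda'}\psi',a\psi\rangle .$$
If $\psi$ is normalized and belongs to the branch $E(\lambda)$, then
$$b(\psi,\psi)=2j_\psi(a)=-E'(\lambda).$$

Suppose that $\psi$ and $\psi'$ have the same eigenvalue. If $\lambda\ne\lambda'$, subtracting the two eigenvalue equations gives $b(\psi',\psi)=0$. The same holds if $\lambda=\lambda'$ and $\psi\perp\psi'$, since the derivative of the operator, compressed to the eigenspace, is a multiple of the identity.

Fix an energy $E$. For each remaining $\lambda$, choose an orthonormal family of active eigenfunctions with eigenvalue $E$. We claim that the total number of chosen functions is at most a constant $M$.

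Normalize them by $\varphi:=\psi/\|\psi\|_x$, so that $|b(\varphi,\varphi)|\ge2c_0$. Let $O$ be a ball around $x$ of fixed radius which contains the support of $a$. Pass to the gauge (A.5), centred at $x$, for one of the potentials that occur. All the others differ from it by bounded multiples of $a$. By dominance and (A.6), the functions $\varphi$ are then bounded in $H^1(O)$ by a fixed constant.

An integration by parts gives
$$
\begin{aligned}
b(\varphi',\varphi)-b(\varphi,\varphi)={}&\langle a(\varphi'-\varphi),\Pi_\lambda\varphi\rangle+\langle\varphi'-\varphi,\Pi_\lambda\cdot(a\varphi)\rangle\\
&+(\lambda-\lambda')\langle a\varphi',a\varphi\rangle .
\end{aligned}
$$
For two different chosen functions we have $b(\varphi',\varphi)=0$, and hence
$$2c_0\le C\big(\|\varphi'-\varphi\|_{L^2(O)}+|\lambda'-\lambda|\big).$$
The pairs $(\lambda,\varphi)$ are thus uniformly separated in a fixed precompact subset of $\mathbb R\times L^2(O)$. This proves the claim.

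Finally, change variables from $\lambda$ to $E$ along each branch, as in Lemma 3.3. The integral is at most $M|I|/2$. ∎

### 3.3 Upper bounds on the density of states

**Corollary 3.6.** (i) *Under* (H), *every density-of-states measure has on $\mathbb R\setminus\{0\}$ a Lebesgue density $w$ with*
$$w(E)\le C/|E|\quad\text{for almost all }E.\tag{3.3}$$
*For a stationary field on $\mathbb Z^d$ with all signs equal to one, $\nu$ is absolutely continuous on all of $\mathbb R$.*

(ii) *Under* (B), (R) *and* (D), *every density-of-states measure has a locally bounded Lebesgue density.*

*Proof.* The mass of a bounded open set is lower semicontinuous under vague convergence. Theorems 3.1 and 3.4 therefore pass to the limit, which gives (3.3) and (ii).

It remains to exclude an atom at $0$ in the stationary case. This is the argument of [6]. The links are invertible, so the restriction to $Q_L$ of a solution of $H\psi=0$ is determined by its values in a boundary layer of width two. These restrictions span a space of dimension $O(L^{d-1})$. Hence the projection onto the kernel of $H$, compressed to $Q_L$, has trace $O(L^{d-1})$. Its expected trace is $|Q_L|\,\nu(\{0\})$, and so $\nu(\{0\})=0$. ∎

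## 4 Examples Illustrating the Results of Section 3

### 4.1 The random flux model

Let $d=2$ and $G=\mathrm U(1)$, with all signs equal to one. Let the plaquette fluxes $\phi_p\in\mathbb R/2\pi\mathbb Z$ be independent, with a common bounded density $g$ with respect to normalized Lebesgue measure.

**Corollary 4.1.** *The random flux model satisfies* (3.1) *on free boxes. Its integrated density of states is absolutely continuous, and its density of states obeys* (3.3).

*Proof.* Choose any gauge and apply an independent, uniformly distributed gauge transformation. The links then form a stationary field. In a free box they have the joint density $\prod_pg(\phi_p)$ with respect to Haar measure.

At most $2|\mathcal E|$ plaquettes contain an edge of $\mathcal E$. Bound their factors by $\|g\|_\infty$. The remaining product is a probability density which does not depend on $U_{\mathcal E}$. Thus (H) holds with $K=\|g\|_\infty^2$. ∎

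Property (H) also holds in every dimension for independent links with uniformly bounded densities.

**Corollary 4.2.** *There is $\delta>0$ such that, almost surely, the spectrum of the random flux model in $\{4-\delta\le|E|\le4\}$ is pure point with exponentially decaying eigenfunctions.*

If $0$ lies in the support of $g$, as it does for the uniform distribution, the almost-sure spectrum is $[-4,4]$. The statement is then not empty.

*Proof.* We quote the bootstrap multiscale analysis [11]; see [8, 10] for multiscale analysis of magnetic lattice operators. It yields exponential localization near an energy $E$ from the geometric resolvent identity and three further inputs:

- independence of resolvent norms in distant boxes;
- a Wegner estimate near $E$;
- with probability tending to one as $L\to\infty$, decay faster than every power of $L$ of the resolvent at $E$ between the central third and the boundary of a box of side $L$.

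The first input holds because these norms depend only on the fluxes in the box. The second is (3.1).

For the third we argue in the spirit of [19]. Multiplication by $(-1)^{x_1+x_2}$ turns $H_\Lambda$ into $-H_\Lambda$, so it suffices to take $E=4$. Split the box into rectangles $R$ with sides between $h$ and $2h$, where $h:=\lfloor L^{1/8}\rfloor$. Dropping the edges between rectangles gives
$$\langle\psi,(4-H_\Lambda)\psi\rangle\ge\sum_RD_R,\qquad D_R:=\sum_{(x,y)\subset R}|\psi(x)-U_{xy}\psi(y)|^2 .$$

With probability tending to one, every rectangle contains a plaquette with $|1-e^{i\phi_p}|\ge c$. Going around this plaquette shows that $|\psi(x_0)|^2\le CD_R$ at one of its corners $x_0$. The diamagnetic inequality
$$\big||\psi(x)|-|\psi(y)|\big|\le|\psi(x)-U_{xy}\psi(y)|,$$
summed along paths from $x_0$, gives $\sum_{x\in R}|\psi(x)|^2\le Ch^3D_R$.

Hence $H_\Lambda\le4-cL^{-3/8}$. By the Combes–Thomas estimate, the required resolvent norm is at most $\exp(-cL^{5/8})$ for large $L$. ∎

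**Remark 4.3.** (i) Klopp, Nakamura, Nakano and Nomura [10] prove a Wegner estimate and band-edge localization when the fluxes occur in pairs of opposite sign. Erdős and Hasler [8] treat independent fluxes under the restrictions mentioned in Section 1. Neither work covers independent uniform fluxes.

(ii) For uniform fluxes one expects
$$w(E)\sim|E|^{-1}\exp\big(-c\,\big|\ln|E|\big|^{\kappa}\big)\quad\text{as }E\to0,$$
with $\kappa=1/2$ according to [9] and $\kappa=2/3$ according to [18]. In either case the exponent in (3.3) would be optimal. We prove no lower bound on $w$, and our constant $C$ is not explicit.

### 4.2 Lattice gauge theories

Let $\Lambda$ be a torus with even sides. The staggered Dirac operator is
$$(D\psi)(x):=\sum_{\mu=1}^d(-1)^{x_1+\dots+x_{\mu-1}}\big(U_{x,x+e_\mu}\psi(x+e_\mu)-U_{x,x-e_\mu}\psi(x-e_\mu)\big).$$
Give the links the density proportional to
$$\exp\Big(\beta\sum_p\operatorname{Re}\operatorname{Tr}U_p\Big)\det(D+M)^{N_f},\tag{4.1}$$
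where $U_p$ is the product of the links around the plaquette $p$. Here $\beta\in\mathbb R$, $M>0$ and $N_f\ge0$.

**Corollary 4.4.** *The eigenvalues of $iD$ satisfy* (3.1), *with a constant depending only on $d,G,\beta,M$ and $N_f$.*

*Proof.* Conjugation by the function equal to $1$ on even sites and $i$ on odd sites turns $iD$ into $H_\Lambda$ for suitable signs. The spectrum is symmetric, so $\ln\det(D+M)=\operatorname{Tr}f(H_\Lambda)$ with $f(E)=\frac12\ln(E^2+M^2)$.

Changing the links in $\mathcal E$ is a perturbation of rank at most $2n|\mathcal E|$. It changes this trace by at most $2n|\mathcal E|\int_{-2d}^{2d}|f'|$. The plaquette sum changes by at most $C|\mathcal E|$. The conditional density of $U_{\mathcal E}$ is therefore at most $K^{|\mathcal E|}$, which implies (H). ∎

### 4.3 Multi-scale fields in the plane

Let $u\in C^1_c(\mathbb R^2)$ with $\int u\ne0$, and put $u_{k,z}(x):=u(2^k(x-z))$. Consider
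$$B=B_0+\sum_{k\ge0}\sigma_k\sum_{z\in2^{-k}\mathbb Z^2}\omega_{k,z}u_{k,z}.\tag{4.2}$$
Here $B_0$ is bounded and Lipschitz, $\sigma_k>0$, and $\sum_k2^k\sigma_k<\infty$. The $\omega_{k,z}\in[-1,1]$ are independent and have densities bounded by a constant that depends only on $k$.

**Corollary 4.5.** *Suppose that* (4.2) *satisfies the last condition in* (B), *as it does if $B\ge b>0$. Then Theorem 3.4 applies, and the integrated density of states is locally Lipschitz continuous.*

*Proof.* The other conditions in (B) follow from the summability of $2^k\sigma_k$. As test fields take
$$\sigma_ke_2\int_0^{2^{-k}}u_{k,z}(\cdot-se_1)\,ds\quad\text{and}\quad-\sigma_ke_1\int_0^{2^{-k}}u_{k,z}(\cdot-se_2)\,ds .$$
After normalization they converge, as $k\to\infty$, to point masses at the dyadic point $z$ in the two coordinate directions. This gives (R).

The curl of each test field is $\sigma_k(u_{k,z}-u_{k,z'})$, where $z'$ is a neighbour of $z$ in $2^{-k}\mathbb Z^2$. Write $(\omega_{k,z},\omega_{k,z'})=(\tau+\lambda,\tau-\lambda)$. The pair $(\tau,\lambda)$ has a bounded density supported in $[-1,1]^2$. This gives (D), with $\tau$ uniformly distributed in the definition of $A'$. ∎

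**Remark 4.6.** Fields of the form (4.2) were introduced in [7], where the Wegner estimate has a higher power of the volume. Ueki [21] carried that approach over to certain Gaussian fields. The estimates of [12, 14] concern random vector potentials at energies outside the unperturbed spectrum. Theorem 3.4 covers neither unbounded fields nor fields that are random on a single scale only.

## A On the Currents of Eigenfunctions

This appendix is deterministic.

### A.1 Dominant sites

The restriction to sites where the local norm is not much smaller than nearby is a known device; see [3, 20].

**Lemma A.1.** *Every $\psi\neq0$ satisfies $\|\psi\|^2\le(5/3)^d\sum_{x\ \mathrm{dominant}}\|\psi\|_x^2$.*

*Proof.* Given $y$, let $x$ maximize $2^{-|x-y|_1}\|\psi\|_x$. The triangle inequality shows that $x$ is dominant. Moreover, $\|\psi\|_y\le2^{-|x-y|_1}\|\psi\|_x$. Square and sum over $y$, using $\sum_y4^{-|y|_1}=(5/3)^d$. ∎

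### A.2 Currents on the lattice

**Proposition A.2.** *There are $L_0$ and $C$, depending only on $d$ and $G$, with the following property. On every box with sides at least $L_0$ there are weights $w_e\ge0$ such that, for Haar-almost all $U$,*
$$|E|\,\|\psi\|^2\le C\sum_ew_eJ_e(\psi)\quad\text{whenever }H_\Lambda\psi=E\psi .$$
*The weight $w_e$ depends only on links within distance $C$ of $e$, does not depend on $U_e$, and has Haar integral at most $C$.*

We use four standard facts. The first three are in [2, Sects. 2.6, 2.8, 9.3], and the fourth follows from the Weierstrass preparation theorem.

(a) A semi-algebraic map does not increase dimension. The dimension of its domain is at most that of its image plus the largest dimension of a fibre.

(b) A semi-algebraic set has the same dimension as its Zariski closure.

(c) (Łojasiewicz) Let $f$ and $g$ be continuous semi-algebraic functions on a compact semi-algebraic set, and suppose that $f=0$ implies $g=0$. Then $|g|^p\le C|f|$ for some $p$ and $C$.

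(d) If $P\not\equiv0$ is real-analytic on a compact connected analytic manifold, then $|P|^{-\gamma}$ is integrable for some $\gamma>0$.

Let $\mathcal G_\ell$ be the manifold of link configurations on the edges of $Q_\ell$. A *local solution* is a function $\psi:Q_\ell\to\mathbb C^n$ which, for some $E\in[-2d,2d]$, satisfies
$$\sum_{y\sim z}W_{zy}\psi(y)=E\psi(z),\qquad z\in Q_{\ell-1}.\tag{A.1}$$

The equation at $x+e_j$ gives a *step in direction $e_j$* from a site $x$ with $\psi(x)\ne0$. It leads to a site $x'$ with
$$|\psi(x')|\ge|\psi(x)|/(4d).\tag{A.2}$$
The $j$-th coordinate increases by $1$ or $2$, and every other coordinate changes by at most $1$.

For a local solution put $J:=\max_eJ_e(\psi)$ and
$$\alpha_z:=\sum_{y,y'\sim z}|W_{zy}\psi(y)\wedge W_{zy'}\psi(y')|,\qquad\Gamma:=\sum_{x\in Q_{\ell-2}}|\psi(x)|\prod_{z\sim x}\alpha_z .$$
We call $z$ *collinear* if $\alpha_z=0$. Thus $\Gamma=0$ means that every site of $Q_{\ell-2}$ in the support of $\psi$ has a collinear neighbour.

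**Lemma A.3.** *There are $\ell$ and a polynomial $P\not\equiv0$ on $\mathcal G_\ell$ with the following property. If, for some choice of signs, $U$ admits a local solution with $\psi(0)\ne0$ and $J=\Gamma=0$, then $P(U)=0$.*

*Proof.* Let $S$ be the support of such a solution and put $M_r:=|S\cap Q_r|$. We show that $U$ must satisfy more conditions than the solution has parameters.

*Choice of a radius.* Repeated steps in direction $e_1$ from the origin give $M_{2t}\ge t+1$. Put
$$r_0:=4(2d+1),\qquad\kappa:=\frac1{2q(2d+1)} .$$
Then $M_{r_0}>2(2d+1)$. Choose $\ell=r_0+2t$ with $t$ so large that $(1+\kappa)^t>(2\ell+1)^d$. Since $M_\ell\le(2\ell+1)^d$, there is an $r$ with $r_0+2\le r\le\ell$ and $M_r\le(1+\kappa)M_{r-2}$. For this $r$,
$$1+q(M_r-M_{r-2})<\frac{M_{r-2}}{2d+1}.\tag{A.3}$$

*Discrete data.* On $S\cap Q_r$ write $\psi(x)=\rho_x\xi_x$ with $\rho_x>0$ and $|\xi_x|=1$. Let $F$ be the set of edges with both ends in $S\cap Q_r$. Let $Z$ be the set of sites outside $S$ which have a neighbour in $S\cap Q_{r-2}$, and let $Z_0$ be its collinear part. For $z\in Z$, let $m_z$ be the number of its neighbours in $S$. The following conditions hold.

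1. For $(x,y)\in F$, we have $W_{xy}\xi_y=\sigma_{xy}\xi_x$ with $\sigma_{xy}=\pm1$, because $J=0$.
2. For $z\in Z_0$, there are signs $\tau_{zy}$ such that $\tau_{zy}W_{zy}\xi_y$ is the same for all neighbours $y\in S$ of $z$.
3. For $z\in Z\setminus Z_0$, we have $\sum_y\rho_yW_{zy}\xi_y=0$, and the vectors $W_{zy}\xi_y$ do not lie on one real line.

There are finitely many possibilities for $r$, $S\cap Q_r$, $Z_0$ and the signs $s,\sigma,\tau$. We fix one of them.

*Counting parameters.* Equation (A.1) gives the real linear equations
$$\sum_y\sigma_{zy}\rho_y=E\rho_z\quad(z\in S\cap Q_{r-1}),\qquad\sum_y\tau_{zy}\rho_y=0\quad(z\in Z_0).$$
In particular, $m_z\ge2$ on $Z_0$.

Since $\Gamma=0$, each $x\in S\cap Q_{r-2}$ has a neighbour in $S$ or in $Z_0$. Hence $\rho_x$ occurs with coefficient $\pm1$ in one of these equations. It then occurs in at least one member of any basis chosen from the equations.

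Each equation contains at most $2d+1$ unknowns. The system therefore has rank at least $M_{r-2}/(2d+1)$, for every $E$. So the triples $(E,\rho,\xi)$ form a set of dimension at most
$$1+qM_r-\frac{M_{r-2}}{2d+1}.$$
By (A.3), this is strictly less than $qM_{r-2}$.

*Counting conditions.* Fix $(E,\rho,\xi)$. Conditions 1–3, for different edges of $F$ and different sites of $Z$, concern disjoint sets of links. For each link, $U\mapsto U\xi$ is a submersion onto the unit sphere.

Condition 1 thus has codimension $q-1$, and condition 2 has codimension $(q-1)(m_z-1)$. Condition 3 has codimension $q$. Indeed, the map $(\eta_y)\mapsto\sum_y\rho_y\eta_y$ on a product of spheres has a differential with range $\sum_y\eta_y^\perp$. This is all of $\mathbb R^q$ unless the $\eta_y$ lie on one line.

As $d,q\ge2$ and $m_z\le2d$, these three codimensions satisfy
$$q-1\ge\frac{2q}{2d},\qquad(q-1)(m_z-1)\ge\frac{qm_z}{2d},\qquad q\ge\frac{qm_z}{2d}.$$
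Each of the $2d$ edges at a site of $S\cap Q_{r-2}$ lies in $F$ or ends in $Z$. The total codimension is therefore at least
$$\frac q{2d}\Big(2|F|+\sum_{z\in Z}m_z\Big)\ge qM_{r-2}.$$

By (a), the admissible quadruples $(U,E,\rho,\xi)$ form a semi-algebraic set of dimension less than $\dim\mathcal G_\ell$. The same holds for its projection to $\mathcal G_\ell$, and for the finite union of these projections over the discrete data. Fact (b) now provides $P$. ∎

We keep this $\ell$ and normalize $|P|\le1$.

**Lemma A.4.** *There are $p$ and $C$ such that every local solution with $\max|\psi|\le1$ satisfies*
$$|E|\,\big(|\psi(0)|\,|P(U)|\big)^p\le CJ .\tag{A.4}$$

*Proof.* The sine of the angle between two real lines is a metric. Hence
$$|v|\,|u\wedge u'|\le|u'|\,|u\wedge v|+|u|\,|u'\wedge v| .$$
With $v=\psi(z)$, this gives $|\psi(z)|\alpha_z\le CJ$.

By (A.1), $|E||\psi(x)|\le\sum_{z\sim x}|\psi(z)|$. Multiply by $\prod_{z\sim x}\alpha_z$ and use that the $\alpha_z$ are bounded. We obtain $|E|\Gamma\le CJ$.

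The quadruples $(s,U,E,\psi)$ which satisfy (A.1), $|E|\le2d$ and $\max|\psi|\le1$ form a compact semi-algebraic set. By Lemma A.3, the function $|\psi(0)|P(U)$ vanishes on this set wherever $J+\Gamma$ does. Fact (c) gives
$$(|\psi(0)||P(U)|)^p\le C(J+\Gamma).$$
Multiplication by $|E|\le2d$ proves (A.4). ∎

The power $|P|^{-p}$ need not be integrable. We overcome this by using many disjoint cubes at once.

*Proof of Proposition A.2.* Take $\gamma$ from (d), and an integer $k\ge2$ with $p/(k-1)\le\gamma$. Put
$$t:=k(2\ell+1),\qquad R:=2^{d+1}t+\ell,\qquad L_0:=2R+2 .$$
Let $P_y$ denote $P$ evaluated on the links of $y+Q_\ell$. We may assume that no $P_y$ vanishes.

Let $x$ be dominant for the eigenfunction $\psi$. After reflecting axes if necessary, $x+Re_j\in\Lambda$ for all $j$. Starting at $x$, make $2^{d-j}t$ steps in direction $e_j$, for $j=1,\dots,d$ in this order. All sites visited lie in $\Lambda$, since $\psi$ does not vanish there.

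The steps in direction $e_j$ take us at least $2^{d-j}t$ away from the $j$-th lower face. The later steps lose at most $2^{d-j}t-t$ of this distance. So we end at distance at least $t$ from all lower faces. On a torus this precaution is unnecessary but harmless.

Now make $(k-1)(2\ell+1)$ further steps in direction $e_1$. Record the starting site and every $(2\ell+1)$-th site after it. We have made at most $2^dt$ steps in total.

We obtain sites $y_1,\dots,y_k$ such that the cubes $y_i+Q_\ell$ are pairwise disjoint and lie in $\Lambda\cap(x+Q_R)$. By (A.2), $|\psi(y_i)|\ge c|\psi(x)|$. By dominance, $|\psi|\le2^{dR}|\psi(x)|$ on all these cubes.

Among the edges of the $k$ cubes, let $e$ carry the largest current, and suppose it belongs to the cube with index $i_0$. Apply Lemma A.4 to $\psi/(2^{dR}|\psi(x)|)$ in each cube. This gives
$$|E|\,|\psi(x)|^2\le CJ_e(\psi)\,|P_{y_i}|^{-p},\qquad i=1,\dots,k .$$
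The geometric mean over $i\ne i_0$ yields
$$|E|\,|\psi(x)|^2\le CJ_e(\psi)\prod_{i\ne i_0}|P_{y_i}|^{-\gamma}.$$

Define $w_e$ as the sum of $\prod|P_y|^{-\gamma}$ over all families of $k-1$ pairwise disjoint cubes $y+Q_\ell\subset\Lambda$ which lie within distance $2R$ of $e$ and do not have $e$ as an edge. There are boundedly many such families. Under Haar measure the factors of each product are independent and integrable. So $w_e$ has the stated properties.

Each edge $e$ arises from boundedly many dominant sites $x$. Summing over $x$ and using Lemma A.1 completes the proof. ∎

### A.3 Currents in the continuum

We shall use the gauge
$$A_j(x)=\int_0^1s\sum_ix_iB_{ij}(sx)\,ds .\tag{A.5}$$
Under (B), it is bounded and Lipschitz on each compact set, with constants depending only on the set and on $K$.

If $H_\Lambda(A)\psi=E\psi$ with $E\le E_0$, testing the equation against $\chi^2\psi$ gives
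$$\|\chi\Pi\psi\|\le C\big(\|\chi\psi\|+\|\psi\nabla\chi\|\big)\tag{A.6}$$
for every real $\chi\in C_c^1(\mathbb R^d)$.

**Proposition A.5.** *Assume* (R) *and fix $K$ and $E_0$. There are $m\in\mathbb N$ and $c_0>0$ with the following property. Let $A$ obey* (B), *let $\Lambda$ have side at least $m$, and let $x$ be dominant for an eigenfunction $\psi$ of $H_\Lambda(A)$ with eigenvalue at most $E_0$. Then*
$$|j_\psi(a_{i,y})|\ge c_0\|\psi\|_x^2$$
*for some $i\le m$ and some $y$ with $|y-x|_\infty\le m$.*

*Proof.* Suppose not. For each $m$ there is then a counterexample $(\Lambda_m,A_m,V_m,E_m,\psi_m)$ with $c_0=1/m$. After a translation by a lattice vector, we may assume that $x=0$ and $\|\psi_m\|_0=1$. We use the gauge (A.5).

By dominance and (A.6), the $\psi_m$ are bounded in $H^1_{\rm loc}(\mathbb R^d)$. Along a subsequence:

- $A_m\to A$ and $B_m\to B=dA$ locally uniformly;
- $V_m\to V$ weak-$*$ in $L^\infty$, and $E_m\to E$;
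- $\Lambda_m$ converges to a product $O$ of open half-lines or lines;
- $\psi_m\to\psi$ strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$.

The limit satisfies $\|\psi\|_0=1$, vanishes almost everywhere outside $O$, and solves $(\Pi^2+V-E)\psi=0$ in $O$. By elliptic regularity it is $C^1$ in $O$.

The tested currents converge, since they pair a strongly convergent factor with a weakly convergent one. Hence $j_\psi(a_{i,y})=0$ for all $i$ and $y$. By (R), the continuous vector field $\operatorname{Re}(\overline\psi\,\Pi\psi)$ vanishes in $O$.

Where $\psi\ne0$, write locally $\psi=|\psi|e^{i\theta}$. The current is then $|\psi|^2(\nabla\theta-A)$, so $A=\nabla\theta$ and $B=0$ there.

A non-zero solution of an equation with principal part $-\Delta$ and locally bounded lower-order coefficients cannot vanish on an open subset of a connected domain [15, Thm. 17.2.6]. So the set where $\psi\ne0$ is dense in $O$, and $B=0$ throughout $O$.

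But $O$ contains a closed ball of radius $K$, and the last condition in (B) survives the limit. This is a contradiction. ∎
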